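\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Long-time asymptotics for the Alber equation:
nonlinear Landau damping and soliton resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\bf Abstract.} We formulate an operator Riemann--Hilbert problem for the
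Alber equation on the line, around any Penrose-stable Schwartz spectrum.
For an open dense set of Schwartz perturbations, of any size, we prove that
the solution is global and that its density resolves into finitely many
solitons and an explicit term of order $1/t$. All small perturbations belong
to this set and carry no solitons. This proves nonlinear Landau damping,
with modified scattering.
\end{quote}

\section{Introduction}

Zakharov and Manakov \cite{ZM} found that the long-time behavior of a
decaying solution of the nonlinear Schr\"odinger (NLS) equation can be read
off from its scattering data. Deift and Zhou \cite{DZ} showed how to prove
such formulas by analyzing an oscillatory Riemann--Hilbert (RH) problem.
For the focusing NLS equation with generic data this leads to soliton
resolution \cite{BJM}. Equations with several components bring a new
difficulty: the diagonal part of the jump is removed by a matrix function
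$\delta$ for which there is no formula. Geng and Liu \cite{GL}, for the
coupled NLS system, and Guo, Liu and Wang \cite{GLW}, for the Sasa--Satsuma
equation, write the problem in block form and compute with the explicit
scalar function $\det\delta$. Recent work treats coupled NLS systems with
solitons \cite{HLS} and on a nonzero background \cite{GZW}. These results
all concern finitely many components.

This paper is devoted to an equation with a continuum of components, none of
which decays in space. It is the Alber equation \cite{Al}
\begin{equation}\label{alber}
iQ_t+Q_{xx}-Q_{yy}=2\big(\rho(x,t)-\rho(y,t)\big)\big(\check g(x-y)+Q\big),
\qquad \rho(x,t)=Q(x,x,t),
\end{equation}
with the initial datum
\begin{equation}
Q(x,y,0)=Q_0(x,y)=\overline{Q_0(y,x)},\qquad Q_0\in\cS(\R^2).
\end{equation}
Here $g\in\cS(\R)$ is real and $\check g(s)=\frac1{2\pi}\int g(p)e^{ips}dp$.
With $D=-i\partial_x$ and $\gamma=g(D)+Q$, the equation reads
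\[
i\gamma_t=[H,\gamma],\qquad H=D^2+V,\qquad V=2\rho .
\]
For $\gamma\ge0$ this is the Hartree equation for an infinite gas with
repulsive contact interaction. For $\gamma\le0$ it is the focusing equation
for the two-point correlation $-\gamma$ of a random sea with power spectrum
$-g$. We impose no sign condition. For $z,\zeta$ in the closed lower
half-plane $\overline{\C_-}$ put
\begin{equation}\label{eps}
\varepsilon(z,\zeta)=1+\int_0^\infty\!\!\int_0^\infty
\check g(s+s')e^{-izs-i\zeta s'}ds\,ds' .
\end{equation}
In the interior, $\varepsilon=1-\frac1{2\pi}\int
\frac{g(p)\,dp}{(z-p)(\zeta-p)}$. Thus $\varepsilon(c+\frac k2,c-\frac k2)$
is the dispersion function of the linearized equation for the mode
$e^{ik(x-2ct)}$. Throughout the paper we assume the usual Penrose stability
condition
\begin{equation}\label{penrose}
\varepsilon(z,\zeta)\ne0\quad\text{whenever}\quad \im z=\im\zeta\le0 .
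\end{equation}
The problem of nonlinear Landau damping is to show that \eqref{penrose}
forces $\rho$ to decay for small $Q_0$.

In dimensions $d\ge2$, scattering of small perturbations of homogeneous
states of the Hartree equation was proved by Lewin and Sabin \cite{LS},
Chen, Hong and Pavlovi\'c \cite{CHP}, Collot and de Suzzoni \cite{CdS}, and
Borie, Hadama and Sabin \cite{BHS}. See \cite{NY} for the Hartree--Fock
equation with $d\ge3$. On the line the potential decays only like $1/t$, so
the problem is of long range and these arguments do not apply.
Athanassoulis, Athanassoulis, Ptashnyk and Sapsis \cite{AAPS} proved local
well-posedness for \eqref{alber}, and Landau damping for its linearization
when $g$ has compact support. Global solutions on the torus were constructed
in \cite{At}. To our knowledge, Landau damping for the nonlinear equation on
the line has remained open, and no long-time description of large
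perturbations was known.

Our aim is to settle the first question, and the second for generic data.
We attach to $Q_0$ a scalar function $a(z)$, analytic in $\C_-$. For generic
$Q_0$ it has finitely many zeros $z_j=\xi_j-i\eta_j$, and
Theorem \ref{main} gives
\[
\rho(x,t)=-\sum_{j=1}^N\eta_j^2\sech^2\big(\eta_j(x-2\xi_jt-x_j)\big)
+\frac{\log|a(x/2t)|}{2\pi t}+\text{error}.
\]
If $Q_0$ is small in $L^1(\R^2)$, then it is generic and $N=0$.

The idea we take from \cite{GL,GLW} is to look for a scalar quantity in a
problem with many components. As in those papers, the analysis involves a
non-explicit factor and a scalar function given by the Plemelj formula.
Our scalar function is \eqref{delta}. We do not use the estimates of those
papers, and we do not approximate the non-explicit factor by a scalar one.
Three new steps are needed. First, the Penrose condition turns the direct
problem into a Volterra equation, which can be solved for data of any size.
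Second, once the solitons are removed, a change of unknown removes the
background as well and leaves the density unchanged. Third, a commutator
estimate with logarithmic loss takes the place of contour deformation and of
the parabolic cylinder model.

Several tools are classical. The formal integrability of the NLS system with
infinitely many components goes back to Zakharov \cite{Za}, and scalar Lax
operators like \eqref{Lambda} appear in reductions of the KP hierarchy
\cite{KSS}. Dressing by Volterra operators is due to Zakharov and Shabat
\cite{ZS}, and the nonlocal RH problem to Manakov \cite{Ma}. We also use the
binary Darboux transformation \cite{MS}, the logarithmic cost of triangular
truncation \cite{KP}, and the vector field approach to modified scattering
\cite{HN,LiS}. Our notion of generic data is modeled on \cite{BC}.
Individual solitons on an incoherent background are known in optics
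\cite{Ch,Co}.

Section 2 constructs the eigenfunctions and the RH problem. Section 3
removes the solitons and the background and derives the asymptotic formula.
The appendix shows that generic data form an open dense set.

\section{Riemann--Hilbert problem}

By \cite[Theorems 3.1 and 3.2]{AAPS}, equation \eqref{alber} has a unique
maximal solution $Q\in C^\infty([0,t^*);\cS(\R^2))$, and if $t^*<\infty$
then $\|\widehat Q(t)\|_{L^1(\R^2)}\to\infty$ as $t\to t^*$. By uniqueness
$Q(t)$ is Hermitian. Duhamel's formula gives
\[
\|\widehat Q(t)\|_1\lesssim\|\widehat Q_0\|_1
+\int_0^t\|\widehat V\|_1\big(\|g\|_1+\|\widehat Q\|_1\big)dt' .
\]
By Gronwall's inequality,
\begin{equation}\label{cont}
t^*<\infty\quad\Longrightarrow\quad\sup_{t<t^*}\|\rho(t)\|_{H^1}=\infty .
\end{equation}

\subsection{The Lax pair and its eigenfunctions}

We identify operators with their kernels. Unless stated otherwise, operator
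identities are understood on $\cS(\R)$. We write
\[
K_+(x,y)=K(x,y)1_{x\ge y},\qquad K'=i[D,K]=(\partial_x+\partial_y)K,\qquad
(T_sf)(x)=f(x-s).
\]
Let $\cK$ be the space of kernels that are supported in $\{x\ge y\}$, are
smooth on this closed half-plane, and have all derivatives
$O(\langle x-y\rangle^{-n})$ for every $n$. Let $\cS_+\subset\cK$ consist of
those whose derivatives all decrease rapidly in $(x,y)$. Then $\cK$ is an
algebra, $\cS_+$ is a two-sided ideal, and a product of two elements of
$\cK$ vanishes on the diagonal. If $K\in\cK$, then $K$ and $K^*$ preserve
$\cS(\R)$, and $K$, $DK$, $KD$, $[x,K]$ are bounded on $L^2$. Integration by
parts gives
\begin{equation}\label{D2K}
[D^2,K]=-(K_{xx}-K_{yy})_+-2K'(x,x),
\end{equation}
where the last term is a multiplication operator.

Define
\begin{equation}\label{Lambda}
\Lambda=D+i\gamma_+=\Lambda_0+iQ_+,\qquad
\Lambda_0=D+i\int_0^\infty\check g(s)T_s\,ds .
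\end{equation}
If $\gamma(x,y)=u(x)u(y)^*$ for a row vector $u$, then $\Lambda\psi=z\psi$
is what remains of the block system $\psi_x=iz\psi+u\Psi$, $\Psi_x=u^*\psi$
after the vector block $\Psi$ is eliminated. By \eqref{D2K} and
\eqref{alber}, $i\Lambda_t-[H,\Lambda]=2i\rho_x-iV_x$. Hence we have the Lax
equation
\begin{equation}\label{lax}
i\Lambda_t=[H,\Lambda].
\end{equation}

Put $(\cI K)(x,y)=\int_0^\infty K(x-\sigma,y-\sigma)d\sigma$, and let
\[
\cW_0=\cI\cS_+,\qquad \cW=1+\cW_0 .
\]
Thus $w\in\cW_0$ means that $w\in\cK$, $w'\in\cS_+$ and $w(x,x-s)\to0$ as
$x\to-\infty$. The limit $\alpha(s)=\lim_{x\to+\infty}w(x,x-s)$ belongs to
$\cS([0,\infty))$. Together with their derivatives, $w$ decreases rapidly in
the region $y\le0$, and $w-\alpha(x-y)$ decreases rapidly in the region
$x\ge0$. For $W=1+w\in\cW$ and $z\in\overline{\C_-}$ we have
$We^{izx}=m_W(x,z)e^{izx}$, where
\[
m_W(x,z)=1+\int_0^\infty w(x,x-s)e^{-izs}ds .
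\]
Set $a_W(z)=\lim_{x\to+\infty}m_W(x,z)$, so that $a_W(D)=1+\alpha(x-y)$.
The set $\cW$ is closed under products, $a_{W_1W_2}=a_{W_1}a_{W_2}$, and
$a_W\equiv1$ if and only if $w\in\cS_+$.

\begin{lemma}\label{wiener}
{\rm(1)} Let $d\in\{1,2\}$, $e\in\cS([0,\infty)^d)$ and
$\hat e(z)=\int e(s)\exp(-iz\cdot s)ds$. If $1+\hat e$ has no zero in
$(\overline{\C_-})^d$, then $(1+\hat e)^{-1}=1+\hat r$ with
$r\in\cS([0,\infty)^d)$.

{\rm(2)} If $W\in\cW$ and $a_W$ has no zero in $\overline{\C_-}$, then $W$
has an inverse in $\cW$.
\end{lemma}
\begin{proof}
(1) Wiener's lemma in the convolution algebras
$L^1([0,\infty)^d,(1+|s|)^nds)$ gives a function $r$ that lies in all of
them. The identity $r=-e-e*r$ shows that $r$ is continuous and rapidly
decreasing. Differentiating it, with the derivative placed on $e$, gives the
same for each derivative by induction.

(2) By (1), $1/a_W=1+\hat r$. Let $\vartheta$ be smooth, equal to $0$ on
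$(-\infty,1]$ and to $1$ on $[2,\infty)$. Then
$W_1=1+\vartheta(x)r(x-y)\in\cW$, and both $WW_1$ and $W_1W$ belong to
$1+\cS_+$. It remains to invert $1+k$ for $k\in\cS_+$. Since
$|k(x,y)|\lesssim\langle x\rangle^{-2}$, the Volterra series converges to
$1+\kappa$ with a bounded kernel $\kappa$. The identities
$\kappa=-k-k\kappa=-k-\kappa k$ give rapid decrease in $x$ and in $y$.
Differentiating the first in $x$ and the second in $y$ gives
$\kappa\in\cS_+$ by induction.
\end{proof}

The background enters through the map
\[
\cE K=K+\int_0^\infty\!\!\int_0^\infty\check g(s+s')\,T_sKT_{s'}\,ds\,ds' .
\]
The kernel of $T_sKT_{s'}$ is $K(x-s,y+s')$. Hence $\cE$ preserves $\cK$ and
$\cS_+$ and does not change values on the diagonal. From
$[T_\sigma,K]=-\int_0^\sigma T_sK'T_{\sigma-s}\,ds$ we obtain
\begin{equation}\label{comm}
[\Lambda_0,K]=-i\,\cE K' .
\end{equation}

\begin{lemma}\label{Einv}
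The function $\varepsilon$ has no zero in $(\overline{\C_-})^2$. There is
$r\in\cS([0,\infty)^2)$ such that
$\cE^{-1}K=K+\iint r(s,s')T_sKT_{s'}\,ds\,ds'$.
\end{lemma}
\begin{proof}
The function $\varepsilon$ is continuous and tends to $1$ as
$|z|+|\zeta|\to\infty$. For fixed $\zeta\in\overline{\C_-}$, the function
$k\mapsto\varepsilon(\zeta+k,\zeta)$ is analytic in $\C_-$, and by
\eqref{penrose} it has no real zero. Its winding number along $\R$ is
continuous in $\zeta$ and vanishes for large $|\zeta|$. It therefore
vanishes for every $\zeta$. Thus $\varepsilon(z,\zeta)\neq0$ when
$\im z\le\im\zeta\le0$, and by symmetry on all of $(\overline{\C_-})^2$.
Now apply Lemma \ref{wiener}(1) to \eqref{eps}. Composing two maps of the
form of $\cE$ amounts to convolving their densities in $(s,s')$.
\end{proof}

Put $c_g=1+\|r\|_{L^1}$, with $r$ as in Lemma \ref{Einv}.

\begin{proposition}\label{jost}
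For every $Q_+\in\cS_+$ there is a unique $W=1+w\in\cW$ with
$\Lambda W=W\Lambda_0$. It depends smoothly on parameters, and
$w'(x,x)=Q(x,x)$. The function $a=a_W$ satisfies
\begin{equation}\label{small}
\sup_{\overline{\C_-}}|a-1|\le\exp\big(c_g\|Q_+\|_{L^1(\R^2)}\big)-1 .
\end{equation}
The only $F\in\cW_0$ with $\Lambda F=F\Lambda_0$ is $F=0$.
\end{proposition}
\begin{proof}
By \eqref{comm}, the equation for $W$ is the case $f=Q_+$ of
\begin{equation}\label{volt}
\cE w'=f+Q_+w,\qquad\text{that is,}\qquad w=\cI\cE^{-1}(f+Q_+w).
\end{equation}
We solve this for any $f\in\cS_+$. Let $\omega(s)$ be $(1+s)^n$ or
$e^{-\eta s}$ with $\eta\ge0$, so that
$\omega(s+s')\le\omega(s)\omega(s')$. For $p\in\{1,\infty\}$ put
\[
|K|_p(x)=\|\omega(s)K(x,x-s)\|_{L^p(ds)},\qquad
c_\omega=1+\iint|r(s,s')|\omega(s+s')ds\,ds' .
\]
Then
\[
|Q_+w|_p(x)\le|Q_+|_1(x)\sup_{y\le x}|w|_p(y),\qquad
|\cI\cE^{-1}K|_p(x)\le c_\omega\int_{-\infty}^x|K|_p(y)\,dy .
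\]
The iterates of \eqref{volt} are therefore bounded by ordered integrals.
The iteration converges, the solution is unique, and
\begin{equation}\label{voltest}
\sup_x|w|_p\le c_\omega\Big(\int|f|_p\Big)\exp\Big(c_\omega\int|Q_+|_1\Big).
\end{equation}
For $f=Q_+$, $p=1$ and $\omega=1$, the $j$th term of the series is at most
$(c_g\|Q_+\|_{L^1})^j/j!$. This gives \eqref{small}.

Taking $p=\infty$ shows that $w$ is continuous and
$O(\langle x-y\rangle^{-\infty})$. Suppose that this holds for its
derivatives up to order $k$. Then $Q_+w$, and hence $w'$, have rapidly
decreasing derivatives up to order $k$. The identities
\[
\partial_x(Q_+w)=Q(x,x)w+(Q_x)_+w,\qquad (Q_+w)'=Q_+'w+Q_+w'
\]
raise the order to $k+1$ for $Q_+w$, and \eqref{volt} then does so for $w'$
and $w$. Thus $w\in\cW_0$. Difference quotients in a parameter solve
equations of the form \eqref{volt}, so the same bounds give smooth
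dependence. Restricting \eqref{volt} to the diagonal gives
$w'(x,x)=Q(x,x)$. The last assertion is the case $f=0$.
\end{proof}

We also need the eigenfunctions normalized at $+\infty$. The map
$K^\sharp(x,y)=K(-y,-x)$ reverses products, preserves $\cK$ and $\cS_+$, and
fixes $\Lambda_0$. Apply Proposition \ref{jost} to $(Q_+)^\sharp$, and apply
$\sharp$ to the result. This gives $\widetilde W=1+\tilde w$ with
$\widetilde W\Lambda=\Lambda_0\widetilde W$, where $\tilde w\in\cK$
decreases rapidly in the region $x\ge0$. The product $\widetilde WW$
commutes with $\Lambda_0$, so $(\widetilde WW)'=0$ by \eqref{comm} and
Lemma \ref{Einv}. Letting $x\to+\infty$ with $x-y$ fixed, we find
\begin{equation}\label{dual}
\widetilde WW=a(D).
\end{equation}

The function $a$ is analytic in $\C_-$, smooth up to $\R$, and tends to $1$
at infinity. If it has no real zero, it has finitely many zeros. We call
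$Q_0$ \emph{generic} if $a$ has no real zero and its zeros are simple and
have distinct real parts. We then write them as
\[
z_j=\xi_j-i\eta_j,\qquad \eta_j>0,\qquad \xi_1<\dots<\xi_N,\qquad N\ge0 .
\]

\begin{proposition}\label{generic}
Generic data form an open dense subset of the Hermitian kernels in
$\cS(\R^2)$. They are also dense among the data with $g(D)+Q_0\ge0$, and
among those with $g(D)+Q_0\le0$.
\end{proposition}
\begin{proof}
The proof is given in the appendix.
\end{proof}

\subsection{Formulation of the Riemann--Hilbert problem}

\begin{theorem}\label{RH}
Let $W(t)$ and $\widetilde W(t)$ correspond to the solution $Q(t)$,
$0\le t<t^*$. Then
\begin{equation}\label{Wt}
iW_t=HW-WD^2,\qquad i\widetilde W_t=D^2\widetilde W-\widetilde WH .
\end{equation}
The function $a$ does not depend on $t$, and with $A=W(0)^*W(0)$ we have
\begin{equation}\label{fact}
W(t)^*W(t)=e^{-itD^2}Ae^{itD^2},\qquad \rho(x,t)=\frac{d}{dx}w(x,x,t).
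\end{equation}
If $a$ has no zero in $\overline{\C_-}$, then $W(t)$ is the only invertible
element of $\cW$ that satisfies the first equation in \eqref{fact}.
\end{theorem}
\begin{proof}
Let $F=iW_t-HW+WD^2$. By \eqref{D2K},
\[
F=(iw_t+w_{xx}-w_{yy}-V(x)w)_++\big(2w'(x,x)-V\big).
\]
The last term vanishes, so $F\in\cW_0$. By \eqref{lax},
$\Lambda F=F\Lambda_0$. Hence $F=0$. The equation for $\widetilde W$ follows
because $Q^\sharp(-t)$ also solves \eqref{alber}. Then
$i\partial_ta(D)=[D^2,a(D)]=0$ by \eqref{dual}. If $U(t)$ is the unitary
propagator of $H(t)$, then \eqref{Wt} gives $W(t)=U(t)W(0)e^{itD^2}$, and
\eqref{fact} follows. Finally, if $W_1$ and $W_2$ are invertible solutions,
then $W_1W_2^{-1}-1=(W_2W_1^{-1}-1)^*$. The two sides are supported on
opposite sides of the diagonal, so both vanish.
\end{proof}

When $a$ has no zeros, \eqref{fact} reads
$W=(W^*)^{-1}e^{-itD^2}Ae^{itD^2}$. The symbol of $W$ is analytic in $\C_-$,
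that of $(W^*)^{-1}$ is analytic in $\C_+$, and both tend to $1$ at
infinity. So \eqref{fact} is a nonlocal RH problem, written in operator
form. Its phase is $zx-z^2t$.

\section{Long-time asymptotic analysis}

From now on $Q_0$ is generic. The phase has the single stationary point
\[
\xi=\frac{x}{2t}.
\]
We write $\ell=\log(2+t)$. Implicit constants may depend on $g$ and $Q_0$,
but not on $x$ or $t$.

\subsection{Transformations of the RH problem}

The first transformation removes the zeros of $a$. Put
\[
b(z)=\prod_{j=1}^N\frac{z-z_j}{z-\bar z_j},\qquad a^\circ=\frac ab,\qquad
E_j(x,t)=e^{iz_jx-iz_j^2t}.
\]
Then $a^\circ$ has no zero in $\overline{\C_-}$, $|a^\circ|=|a|$ on $\R$,
and $|E_j|=e^{\eta_j(x-2\xi_jt)}$.

\begin{lemma}\label{darboux}
There is a smooth curve $W^\circ(t)=1+w^\circ\in\cW$, $0\le t<t^*$, such
that $a_{W^\circ}=a^\circ$, the function $\rho^\circ=(w^\circ)'(x,x)$ is
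real, and
\begin{equation}\label{W0t}
iW^\circ_t=H^\circ W^\circ-W^\circ D^2,\qquad H^\circ=D^2+2\rho^\circ .
\end{equation}
Moreover,
\begin{equation}\label{P}
\rho=\rho^\circ-P_x,\qquad P=\varphi\Gamma^{-1}\varphi^*,\qquad
\Gamma=C+\int_{-\infty}^x\varphi^*\varphi\,dy .
\end{equation}
Here $C$ is a constant positive definite $N\times N$ matrix, and $\varphi$
is the row vector with entries $\varphi_j=W^\circ(E_j+h_j)$, where the $h_j$
are Schwartz solutions of $ih_t=D^2h$. If $N=0$, then $W^\circ=W$ and $P=0$.
\end{lemma}
\begin{proof}
Let $N\ge1$. The bounds in this proof are locally uniform in $t$ and hold
for derivatives as well.

\emph{Step 1: bound states.} Put
$\chi_j=\widetilde W^*e^{i\bar z_jx-i\bar z_j^2t}$. Then
\begin{equation}\label{chi}
\chi_j=e^{i\bar z_jx-i\bar z_j^2t}\big(1+O(x^{-\infty})\big),
\qquad x\to+\infty .
\end{equation}
By \eqref{Wt}, $i\partial_t\chi_j=H\chi_j$. By \eqref{dual} and $a(z_j)=0$
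we have $W^*\chi_j=0$, that is,
\begin{equation}\label{coker}
\chi_j(y)=-\int_y^\infty\overline{w(x,y)}\chi_j(x)\,dx .
\end{equation}
Hence $|\chi_j(y)|\lesssim\langle y\rangle^{-n}\sup_{x\ge y}|\chi_j(x)|$ for
$y\le0$. This shows first that $\chi_j$ is bounded, and then that it
decreases rapidly. Differentiating \eqref{coker} gives $\chi_j\in\cS(\R)$.

Let $\chi=(\chi_1,\dots,\chi_N)$ and $G=\int_x^\infty\chi^*\chi\,dy$. By
\eqref{chi}, $G$ is positive definite. Put $\Gamma=G^{-1}$ and
$\varphi=\chi\Gamma$. Then $\Gamma_x=\varphi^*\varphi$. The matrix
$C=G(-\infty)^{-1}$ does not depend on $t$, because $U(t)$ is unitary.

\emph{Step 2: factorization.} Let $\Theta=1+\theta$ with
$\theta=-(\chi(x)\varphi(y)^*)_+$. The kernel $\theta$ decreases rapidly in
the region $y\le0$. With $\Delta=\diag(e^{i\bar z_jx-i\bar z_j^2t})$,
\eqref{chi} gives $G=\Delta^*(G_0+O(x^{-\infty}))\Delta$ for a constant
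matrix $G_0>0$. So for $y\ge0$ the kernel $\theta$ differs by a rapidly
decreasing kernel from a linear combination of the functions
$e^{i\bar z_j(x-y)}$. Thus $\Theta\in\cW$, and $a_\Theta-1$ is a linear
combination of the functions $(z-\bar z_j)^{-1}$. Also
$\Theta^*\chi=\chi-\varphi G=0$. Letting $x\to+\infty$ in this identity and
using \eqref{chi} gives $a_\Theta(z_j)=0$. Therefore $a_\Theta=b$.

From $\Gamma_x=\varphi^*\varphi$ one checks that the Volterra inverse of
$\Theta$ is $1+(\varphi(x)\chi(y)^*)_+$. Define $W^\circ=\Theta^{-1}W$ as a
product of Volterra kernels. By \eqref{coker},
\begin{align*}
w^\circ(x,y)&=w(x,y)+\varphi(x)\Big(\chi(y)^*+\int_y^x\chi(s)^*w(s,y)\,ds\Big)\\
&=w(x,y)+\int_0^\infty\overline{\theta(x+s,x)}\,w(x+s,y)\,ds .
\end{align*}
The second line shows that $W^\circ\in\cW$, and then $W=\Theta W^\circ$
gives $a_{W^\circ}=a^\circ$. The first line gives $w^\circ(x,x)=w(x,x)+P$
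with $P=\varphi\chi^*=\chi\Gamma\chi^*$. This proves \eqref{P} and shows
that $\rho^\circ$ is real.

\emph{Step 3: time dependence.} Let $f$ be a Schwartz solution of $if_t=Hf$
and put $\Omega=\int_x^\infty\chi^*f\,dy$. Then $\Omega_x=-\chi^*f$ and
$i\Omega_t=\chi^*f_x-\chi_x^*f$. The same formulas hold for $G$, with $\chi$
in place of $f$. They give
\[
i\Omega_t+\Omega_{xx}=-2\chi_x^*f,\qquad
i\Gamma_t+\Gamma_{xx}=2\Gamma\chi_x^*\varphi+2P\varphi^*\varphi .
\]
The second identity yields $(i\partial_t-H)\varphi=2P_x\varphi$, that is,
$i\varphi_t=H^\circ\varphi$. The first then yields
\[
(i\partial_t-H^\circ)(f-\varphi\Omega)
=-2P_xf+2\varphi\chi_x^*f+2\varphi_x\chi^*f=0 .
\]
Take $f=Wh$, where $h$ is any free Schwartz solution. Since
$\int_\R\chi^*f=0$, we have $f-\varphi\Omega=W^\circ h$. This proves
\eqref{W0t}.

\emph{Step 4: the form of $\varphi$.} The algebra $1+\cK$ acts on the smooth
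functions whose derivatives are bounded on every left half-line, and
\eqref{W0t} remains valid on such functions. By Lemma \ref{wiener}(2) we may
set $F=(W^\circ)^{-1}\varphi$. This row vector solves $iF_t=D^2F$. We have
$WF=\Theta\varphi=\varphi-\chi(\Gamma-C)=\chi C$, so
$a(D)F=\widetilde W\chi C$. The right side is a free Schwartz solution by
\eqref{Wt}. Since $a$ has no real zero, it equals $a(D)h$ for a row vector
$h$ of free Schwartz solutions. By Lemma \ref{wiener}(1), $a^\circ(D)$ is
invertible in $1+\cK$. Hence $b(D)(F-h)=0$. Applying $\prod(D-\bar z_j)$
gives $\prod(D-z_j)(F-h)=0$. Therefore $F=(E_1,\dots,E_N)c+h$ with a
constant matrix $c$.

If $cv=0$, then $\varphi v=W^\circ hv\in L^2$, so $v^*\Gamma v$ is bounded.
Since $G\to0$ as $x\to+\infty$, this forces $v=0$. Thus $c$ is invertible.
Replacing $\chi$ by $\chi c^*$ replaces $\varphi$ by $\varphi c^{-1}$ and
changes neither $\Theta$ nor $P$. This gives the stated form.
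\end{proof}

Let $U^\circ(t)$ be the unitary propagator of $H^\circ(t)$. It maps
$\cS(\R)$ onto itself, and
\begin{equation}\label{conj}
W^\circ(t)=U^\circ(t)W^\circ(0)e^{itD^2}.
\end{equation}
The second transformation removes the background. Define
\[
B=(W^\circ)'(W^\circ)^{-1}\in\cS_+,\qquad
Z=W^\circ D(W^\circ)^{-1}=D+iB,\qquad \beta=B+B^* .
\]

\begin{lemma}\label{vacuum}
The kernel $\beta$ is a Schwartz solution of \eqref{alber} with $g=0$, and
$\beta(x,x,t)=\rho^\circ(x,t)$. Moreover,
\begin{equation}\label{Dbound}
\beta(t)=U^\circ\beta(0)U^{\circ*},\qquad Z(t)=U^\circ Z(0)U^{\circ*},\qquad
\|B(t)\|+\|U^{\circ*}DU^\circ-D\|\lesssim1 .
\end{equation}
\end{lemma}
\begin{proof}
The formula for $Z(t)$ follows from \eqref{conj}. It implies the one for
$\beta=-i(Z-Z^*)$. Hence $\|B(t)\|\le\|\beta(t)\|_\HS=\|\beta(0)\|_\HS$,
where $\HS$ denotes the Hilbert--Schmidt norm. The identity
$U^{\circ*}DU^\circ-D=iB(0)-iU^{\circ*}B(t)U^\circ$ completes the proof of
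\eqref{Dbound}.

Since $B(x,x)=\rho^\circ$ is real, $\beta$ is continuous. The equation
$iZ_t=[H^\circ,Z]$ and \eqref{D2K} give
\[
i\beta_t+(\partial_x+\partial_y)(\partial_x-\partial_y)\beta
=2\big(\rho^\circ(x)-\rho^\circ(y)\big)\beta
\]
for $x>y$, and by Hermitian symmetry for $x<y$. Let $j_n(x,t)$ be the jump
of $(\partial_x-\partial_y)^n\beta$ across the diagonal at $(x,x)$. We know
that $j_0=0$. If $j_0,\dots,j_n$ vanish identically, then applying
$(\partial_x-\partial_y)^n$ to the equation gives $\partial_xj_{n+1}=0$. As
$j_{n+1}$ decays, it vanishes. Thus $\beta\in\cS(\R^2)$.
\end{proof}

Expand $\beta(0)$ in the Hermite functions $f_j$. By \eqref{Dbound},
\begin{equation}\label{herm}
\beta(x,y,t)=\sum_{j,k}\beta_{jk}\,(U^\circ f_j)(x)\,\overline{(U^\circ f_k)(y)} .
\end{equation}
The constants $\beta_{jk}$ decrease rapidly, while each Schwartz seminorm of
$f_j$ grows polynomially. So any estimate for $U^\circ f$ whose constant is
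a Schwartz seminorm of $f$ can be summed in \eqref{herm}.

\begin{proposition}\label{global}
The solution is global: $t^*=\infty$.
\end{proposition}
\begin{proof}
Suppose that $t^*<\infty$. By \eqref{Dbound} and \eqref{herm}, $\rho^\circ$
is bounded in $H^1$. By \eqref{cont} with $g=0$, the solution $\beta$
extends beyond $t^*$. Since $(W^\circ)'=\beta_+W^\circ$, the operator
$W^\circ$ is the one that Proposition \ref{jost} assigns to $\beta$ when
$g=0$. So $W^\circ$ also extends, and with it $\varphi$, $\Gamma$ and $P$.

The following bounds hold uniformly on $[0,t^*]$, with all $x$-derivatives.
As $x\to-\infty$, $\varphi$ decreases rapidly and $\Gamma\ge C$. As
$x\to+\infty$, $\varphi_j=a^\circ(z_j)E_j(1+O(x^{-\infty}))$. Hence
$\Gamma=S^*(L+O(x^{-\infty}))S$, where $S=\diag(a^\circ(z_j)E_j)$ and $L$ is
the positive definite matrix
\begin{equation}\label{L}
L_{jk}=\int_{-\infty}^0\overline{e^{iz_js}}\,e^{iz_ks}ds
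=\frac1{i(z_k-\bar z_j)} .
\end{equation}
Thus $P$ tends rapidly to a constant at each end of the line. So
$\rho=\rho^\circ-P_x$ is bounded in $H^1$ on $[0,t^*)$, which contradicts
\eqref{cont}.
\end{proof}

\subsection{Analysis near the stationary phase point $\xi$}

The operator $J=x-2tD=e^{-itD^2}xe^{itD^2}$ equals $2t(\xi-D)$, so it
measures the distance from the stationary point. The next lemma says that
the factor $W^\circ$ commutes with $J$ up to a logarithmic loss. No
smallness is required.

\begin{lemma}\label{log}
Let $M=W^\circ J(W^\circ)^{-1}$ and $X=J-M$. Then $\|X(t)\|\lesssim\ell$ for
$t\ge0$.
\end{lemma}
\begin{proof}
We have $X=[x,w^\circ](W^\circ)^{-1}+2itB\in\cK$. Hence $X=Y_+$, where
$Y=X-X^*=M^*-M$. By \eqref{conj}, $M(t)=U^\circ M(0)U^{\circ*}$, and so
$Y(t)=U^\circ Y(0)U^{\circ*}$. The operators $Y(0)$, $DY(0)$, $Y(0)D$ and
$[x,Y(0)]$ are bounded. Since
$\partial_t(U^{\circ*}xU^\circ)=2U^{\circ*}DU^\circ$, \eqref{Dbound} gives
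$\|U^{\circ*}xU^\circ-x-2tD\|\lesssim t$. Therefore
\begin{equation}\label{Y}
\|Y\|+\|DY\|\lesssim1,\qquad \|[x,Y]\|\lesssim1+t .
\end{equation}

Take $\vartheta$ as in the proof of Lemma \ref{wiener}, and choose $n$ with
$2+t\le2^n<2(2+t)$. Multiply the kernel $Y(x,y)$ by the identity
\[
1_{s\ge0}=1_{s\ge0}\big(1-\vartheta(s)\big)
+\sum_{j=0}^{n-1}\big(\vartheta(2^{-j}s)-\vartheta(2^{-j-1}s)\big)
+\vartheta(2^{-n}s),\qquad s=x-y .
\]
By \eqref{Y}, $Y$ is bounded from $L^2$ to $L^\infty$ uniformly in $t$. So
its rows, and by antisymmetry its columns, are bounded in $L^2$. Schur's
test shows that the first piece has norm $O(1)$.

For the other pieces, note that the kernel $\omega(x-y)K(x,y)$ defines the
operator $\frac1{2\pi}\int\hat\omega(p)e^{ipx}Ke^{-ipx}dp$. Its norm is at
most $\|\hat\omega\|_1\|K\|$, and $\|\hat\omega\|_1$ is invariant under
dilations of $\omega$. Thus each of the $n$ middle pieces has norm $O(1)$.
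The last piece is $2^{-n}\omega(2^{-n}(x-y))$ times the kernel of $[x,Y]$,
where $\omega(s)=\vartheta(s)/s$. This function lies in $H^1$, so
$\hat\omega\in L^1$, and the last piece is $O(1)$ by \eqref{Y}.
\end{proof}

\begin{lemma}\label{disp}
Let $u=U^\circ f$ and $\tilde u=U^\circ\tilde f$ with
$f,\tilde f\in\cS(\R)$. For $t\ge2$,
\begin{equation}\label{ubounds}
\|Ju\|_{H^1}\lesssim\ell,\qquad
\|u_x-i\xi u\|_\infty\lesssim t^{-1}\ell,\qquad
\|u\|_\infty+\|u_x\|_\infty\lesssim t^{-1/2}.
\end{equation}
Put $n(\xi,t)=2t\,u(2t\xi,t)\overline{\tilde u(2t\xi,t)}$. There is a
bounded, continuous, integrable function $n_\infty(\xi)$ such that
\begin{equation}\label{nconv}
\|n(t)-n_\infty\|_{L^\infty}\lesssim t^{-1/4}\ell,\qquad
\|n(t)-n_\infty\|_{L^1(d\xi)}\lesssim t^{-1/2}\ell .
\end{equation}
The constants are bounded by a fixed Schwartz seminorm of $f$ in
\eqref{ubounds}, and by the product of such seminorms of $f$ and $\tilde f$
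in \eqref{nconv}.
\end{lemma}
\begin{proof}
Since $Ju=U^\circ M(0)f+Xu$, Lemma \ref{log} gives $\|Ju\|_2\lesssim\ell$.
By \eqref{herm}, $\|[J,\beta]\|_\HS\lesssim\ell$. Next,
\begin{equation}\label{Du}
Du=U^\circ Z(0)f-iBu,\qquad JBu=[J,\beta]_+u+BJu .
\end{equation}
So $\|JDu\|_2\lesssim\ell$, which gives the first bound in \eqref{ubounds}.
The second follows from $u_x-i\xi u=Ju/(2it)$.

Write $u(x,t)=(2it)^{-1/2}e^{ix^2/4t}v(\xi,t)$, and likewise for $\tilde u$.
Then
\begin{equation}\label{v}
iv_t=-\frac{v_{\xi\xi}}{4t^2}+2\rho^\circ(2t\xi,t)v,\qquad
\|v\|_2=\|f\|_2,\qquad\|v_\xi\|_2=\|Ju\|_2\lesssim\ell .
\end{equation}
Since $\rho^\circ$ is real, $n=v\bar{\tilde v}$ satisfies
$n_t=\frac{i}{4t^2}(v_\xi\bar{\tilde v}-v\bar{\tilde v}_\xi)_\xi$. Let $\mu$
be the supremum of $\|v\|_\infty+\|\tilde v\|_\infty$ over $[t,2t]$, so that
$\mu\lesssim\ell^{1/2}$. For $t\le t'\le2t$ we obtain $n(t')-n(t)=F_\xi$,
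where
\[
t\|F\|_1+\|F_{\xi\xi}\|_1\lesssim\ell,\qquad
t\|F\|_2+\|F_{\xi\xi}\|_2\lesssim\mu\ell .
\]
The Gagliardo--Nirenberg inequalities give
\[
\|F_\xi\|_1\lesssim\|F\|_1^{1/2}\|F_{\xi\xi}\|_1^{1/2}\lesssim t^{-1/2}\ell,
\qquad
\|F_\xi\|_\infty\lesssim\|F\|_2^{1/4}\|F_{\xi\xi}\|_2^{3/4}
\lesssim\mu t^{-1/4}\ell .
\]
Summing over dyadic intervals shows that $n(t)$ converges in
$L^1\cap L^\infty$. Applied to $|v|^2$ and $|\tilde v|^2$, this gives
$\mu\lesssim1$. A second summation now gives \eqref{nconv}. We also obtain
$\|u\|_\infty\lesssim t^{-1/2}$. By \eqref{herm} it follows that
$\|\beta(x,\cdot)\|_2\lesssim t^{-1/2}$, and \eqref{Du} gives the bound on
$u_x$.
\end{proof}

By \eqref{herm} and \eqref{nconv}, there is a real, bounded, continuous,
integrable function $\nu$ such that
\begin{equation}\label{nu}
\|2t\rho^\circ(2t\,\cdot\,,t)-\nu\|_\infty\lesssim t^{-1/4}\ell,\qquad
\|2t\rho^\circ(2t\,\cdot\,,t)-\nu\|_1\lesssim t^{-1/2}\ell .
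\end{equation}
To identify $\nu$, we introduce the scalar function
\begin{equation}\label{delta}
\delta(z,\xi)=\exp\Big(i\int_{-\infty}^\xi\frac{\nu(p)}{p-z}\,dp\Big).
\end{equation}

\begin{lemma}\label{scalar}
Fix $z\in\C_-$ and let $m(x)=m_{W^\circ(t)}(x,z)$. Uniformly for $x\in\R$
and $t\ge2$,
\begin{equation}\label{m}
m=\delta(z,\xi)+O(t^{-1/2}\ell),\qquad m_x=O(t^{-1}),\qquad
m_{xx}=O(t^{-3/2}\ell).
\end{equation}
Moreover, $\nu=\frac1\pi\log|a|$ on $\R$.
\end{lemma}
\begin{proof}
Applying $(W^\circ)'=\beta_+W^\circ$ to $e^{izx}$ gives
\begin{equation}\label{meq}
m_x(x)=\int_0^\infty\beta(x,x-s)e^{-izs}m(x-s)\,ds,\qquad m(-\infty)=1 .
\end{equation}
By \eqref{herm} and \eqref{ubounds},
\[
\int|\beta(x,x-s)|dx\lesssim1,\qquad|\beta|\lesssim t^{-1},\qquad
|\beta'(x,x-s)|\lesssim\langle s\rangle t^{-3/2}\ell .
\]
Since $e^{-izs}$ decays exponentially, Gronwall's inequality gives
$|m|\lesssim1$. The bounds on $m_x$ and $m_{xx}$ follow from \eqref{meq} and
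its derivative.

For $u$ as in Lemma \ref{disp} we have
$\|\partial_x(e^{-ix^2/4t}u)\|_2\lesssim t^{-1}\ell$. Hence
$\|u(x-s)-e^{-i\xi s}u(x)\|_{L^2(dx)}\lesssim\langle s\rangle^2t^{-1}\ell$,
and by \eqref{herm}
\[
\|\beta(x,x-s)-e^{i\xi s}\rho^\circ(x)\|_{L^1(dx)}
\lesssim\langle s\rangle^2t^{-1}\ell .
\]
Insert this and $m(x-s)=m(x)+O(s/t)$ into \eqref{meq}. We obtain
$m_x=i\rho^\circ m/(\xi-z)$ up to an error $O(t^{-1}\ell)$ in $L^1(dx)$. By
\eqref{nu},
\[
\Big\|\partial_\xi m-\frac{i\nu(\xi)}{\xi-z}\,m\Big\|_{L^1(d\xi)}
\lesssim t^{-1/2}\ell .
\]
The modulus of $\delta(z,\cdot)$ is bounded above and below, so integrating
$\partial_\xi(m/\delta)$ gives the first formula in \eqref{m}.

Let $x\to+\infty$ and then $t\to\infty$. Since $a^\circ$ does not depend on
$t$, we find $a^\circ(z)=\delta(z,+\infty)$. Thus
$\frac1\pi\log|a^\circ|$ is the Poisson integral of $\nu$. Passing to the
boundary, where $|a^\circ|=|a|$, completes the proof.
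\end{proof}

In particular $\delta_+=|a|^{-2}\delta_-$ on $(-\infty,\xi)$. This is the
counterpart of the scalar RH problem for $\det\delta$ in \cite{GLW}.

\subsection{The asymptotic formula}

In view of \eqref{P}, \eqref{nu} and Lemma \ref{scalar}, it remains to
evaluate $P_x$. Let $N\ge1$ and let $t$ be large. Write
\[
\varphi_j=e_j+u_j,\qquad e_j=m_{W^\circ(t)}(x,z_j)E_j,\qquad
u_j=W^\circ h_j .
\]
By \eqref{conj}, Lemma \ref{disp} applies to each $u_j$. By \eqref{m},
$|e_j|$ is comparable to $|E_j|$, and for $s\ge0$ the ratio
$q_j(x,s)=e_j(x-s)/e_j(x)$ satisfies
\begin{equation}\label{q}
q_j=e^{-iz_js}\big(1+O(s/t)\big),\qquad
\partial_xq_j=O\big(se^{-\eta_js}t^{-3/2}\ell\big).
\end{equation}

\emph{The soliton terms.} By \eqref{nconv},
\[
C_{jk}+\int_{-\infty}^x\bar u_ju_k\,dy=\widetilde C_{jk}(\xi)+O(t^{-1/2}\ell),
\]
where $\widetilde C(\xi)\ge C$ is a bounded Lipschitz matrix function. With
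$L$ from \eqref{L}, define
\[
e_j^\sigma=e_je^{iz_j\sigma},\qquad
\Gamma^\sigma_{jk}=\widetilde C_{jk}(\xi)+\overline{e_j^\sigma}L_{jk}e_k^\sigma,
\qquad S=\diag\big(\max(1,|e_j|)\big).
\]
Since $C$ and $L$ are positive definite, $S^{-1}\Gamma^0S^{-1}$ and its
inverse are bounded. By \eqref{ubounds}, \eqref{m} and \eqref{q}, the
quantities
\[
S^{-1}(\Gamma-\Gamma^0)S^{-1},\qquad (\varphi_j-e_j)/S_{jj},\qquad
(\partial_x\varphi_j-iz_je_j)/S_{jj}
\]
are all $O(t^{-1/2}\ell)$. Now
$P_x=2\re(\varphi_x\Gamma^{-1}\varphi^*)-P^2$. Because
$\partial_\sigma\Gamma^\sigma=(e^\sigma)^*e^\sigma$, the same expression
formed from $e^\sigma$ and $\Gamma^\sigma$ equals
$\partial_\sigma^2\log\det\Gamma^\sigma$. Therefore
\begin{equation}\label{Pmodel}
P_x=\partial_\sigma^2\log\det\Gamma^\sigma\big|_{\sigma=0}+O(t^{-1/2}\ell).
\end{equation}

Expand the determinant in minors:
\[
\det\Gamma^\sigma=\sum_{|I|=|I'|}c_{II'}(\xi)
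\prod_{k\in I}\overline{e_k^\sigma}\prod_{k\in I'}e_k^\sigma .
\]
The coefficients are bounded and Lipschitz. The diagonal ones are products
of principal minors, $c_{II}=\det L_I\det\widetilde C_{I^c}$, and are
bounded below by a positive constant. Write $c_j=c_{II}$ for
$I=\{1,\dots,j\}$, $0\le j\le N$.

Suppose that $\xi_j$ is the nearest of $\xi_1,\dots,\xi_N$ to $\xi$. For
some $c>0$ we have $|e_k|\ge e^{ct}$ for $k<j$ and $|e_k|\le e^{-ct}$ for
$k>j$. Consider the two terms with coefficients $c_{j-1}$ and $c_j$. At
$\sigma=0$ every other term, with its $\sigma$-derivatives, is $O(e^{-ct})$
times their sum. Hence the main term in \eqref{Pmodel} is
\[
\eta_j^2\sech^2\Big(\log|e_j|+\frac12\log\frac{c_j(\xi)}{c_{j-1}(\xi)}\Big)
+O(e^{-ct}).
\]
By \eqref{m}, the argument equals
$\eta_j(x-2\xi_jt-X_j(\xi))+O(t^{-1/2}\ell)$, where
\[
X_j(\xi)=-\frac1{2\eta_j}\log\frac{|\delta(z_j,\xi)|^2c_j(\xi)}{c_{j-1}(\xi)}
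\]
is bounded and Lipschitz. Replacing $X_j(\xi)$ by the constant
$x_j=X_j(\xi_j)$ costs $O(|\xi-\xi_j|e^{-2\eta_j|x-2\xi_jt|})=O(t^{-1})$.
The other solitons are exponentially small in this region. So, uniformly in
$x$,
\begin{equation}\label{Psol}
P_x=\sum_{j=1}^N\eta_j^2\sech^2\big(\eta_j(x-2\xi_jt-x_j)\big)+O(t^{-1/2}\ell).
\end{equation}

\emph{The region away from the solitons.} Suppose that
\begin{equation}\label{away}
\eta_j|x-2\xi_jt|\ge2\log t\qquad\text{for all } j .
\end{equation}
Let $I=\{j:x>2\xi_jt\}$. Then $|e_j|^{-1}\lesssim t^{-2}$ for $j\in I$, and
$\langle\xi\rangle|e_j|\lesssim t^{-2}$ for $j\notin I$. Let $\hat S$ be the
diagonal matrix with entries $e_j$ for $j\in I$ and $e^{ix^2/4t}$ for
$j\notin I$. Put
\[
\hat\varphi=\varphi\hat S^{-1},\qquad
\hat\Gamma=(\hat S^*)^{-1}\Gamma\hat S^{-1},\qquad\text{so that}\qquad
P=\hat\varphi\hat\Gamma^{-1}\hat\varphi^* .
\]
Since $\hat SS^{-1}$ is unitary, $\hat\Gamma$ and its inverse are bounded.
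By \eqref{ubounds},
\begin{align*}
&\hat\varphi_j=O(1),&&\partial_x\hat\varphi_j=O(t^{-2})&&(j\in I),\\
&\hat\varphi_j=O(t^{-1/2}),&&\partial_x\hat\varphi_j=O(t^{-1}\ell)&&(j\notin I).
\end{align*}
Up to terms that are $O(t^{-2})$ together with their $x$-derivatives,
\[
\hat\Gamma_{jk}=\int_0^\infty\bar q_jq_k\,ds\quad(j,k\in I),\qquad
\hat\Gamma_{jk}=\int_0^\infty\bar q_j\,e^{-ix^2/4t}u_k(x-s)\,ds
\quad(j\in I,\ k\notin I).
\]
In the second case we used that $\xi$ lies between $\xi_1$ and $\xi_N$. For
$j,k\notin I$ we have $\hat\Gamma_{jk}=\Gamma_{jk}$. Now \eqref{q} and
\eqref{ubounds} give
\[
\partial_x\hat\Gamma_{jk}=
\begin{cases}
O(t^{-3/2}\ell),&j,k\in I,\\
O(t^{-1}\ell),&\text{otherwise.}
\end{cases}
\]
They also show that the off-diagonal blocks of $\hat\Gamma$, and hence those
of $\hat\Gamma^{-1}$, are $O(t^{-1/2})$. So the entries of
$p=\hat\varphi\hat\Gamma^{-1}$ are $O(1)$ for $j\in I$ and $O(t^{-1/2})$ for
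$j\notin I$. Consequently, in the region \eqref{away},
\begin{equation}\label{Paway}
P_x=2\re(\hat\varphi_xp^*)-p\hat\Gamma_xp^*=O(t^{-3/2}\ell).
\end{equation}
The sum in \eqref{Psol} is $O(t^{-4})$ there.

\emph{Scattering when $N=0$.} Now $U^\circ=U$ and $\rho^\circ=\rho$. In the
diagonal of \eqref{herm} we may multiply each $Uf_j$ by $e^{-ix^2/4t}$.
Then \eqref{ubounds} gives $\|V_x\|_2\lesssim t^{-3/2}\ell$, and so
\[
\|\partial_t(U^*QU)\|_\HS=\|[V,g(D)]\|_\HS
\le\|V_x\|_2\|s\check g(s)\|_2\lesssim t^{-3/2}\ell .
\]
Thus $U^*QU$ has a limit $Q_*$ in the Hilbert--Schmidt norm.

Let $u=Uf$ and $v$ be as in \eqref{v}, and put $y=e^{i\nu\log t}v$. The
function $\nu=\frac1\pi\log|a|$ has a bounded derivative, so
$\|y\|_{H^1}\lesssim\ell$. By \eqref{v} and \eqref{nu}, $y_t$ is the sum of
a term that is $O(t^{-2}\ell^2)$ in $H^{-1}$ and a term that is
$O(t^{-5/4}\ell)$ in $L^2$. For $t\le t'\le2t$, the difference
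$d=y(t')-y(t)$ therefore satisfies
\[
\|d\|_2^2\lesssim t^{-1}\ell^3+t^{-1/4}\ell\,\|d\|_2 .
\]
Summing over dyadic intervals shows that $y(t)$ converges in $L^2$. With
$\mathcal F$ the unitary Fourier transform, we have
$v=\mathcal F(e^{ix^2/4t}e^{itD^2}u)$. Hence
$\|v-\mathcal Fe^{itD^2}u\|_2\lesssim t^{-1/2}\|Ju\|_2\to0$. Put
\begin{equation}\label{Phi}
\Phi(t)=tD^2+\frac{\log t}{\pi}\log|a(D)| .
\end{equation}
We have shown that the unitary operators $e^{i\Phi(t)}U(t)$ converge on
$\cS(\R)$, hence strongly on $L^2$, to an isometry $\Omega_+$. It follows
that $e^{i\Phi}Qe^{-i\Phi}\to\Omega_+Q_*\Omega_+^*$ in the Hilbert--Schmidt
norm.

Finally, $\|Q_+\|_{L^1}=\frac12\|Q\|_{L^1}$ for Hermitian $Q$, so
\eqref{small} gives an explicit condition under which $|a-1|<1$. Together
with Proposition \ref{global}, Lemma \ref{scalar}, \eqref{P}, \eqref{nu},
\eqref{Psol} and \eqref{Paway}, this proves our main result.

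\begin{theorem}\label{main}
Let $g\in\cS(\R)$ be real and satisfy the Penrose condition \eqref{penrose}.
Let $Q_0\in\cS(\R^2)$ be Hermitian, and let $a$ be given by
Proposition \ref{jost}.

{\rm(1) (Soliton resolution.)} Suppose that $Q_0$ belongs to the open dense
set of generic data, and let $\xi_j-i\eta_j$, $1\le j\le N$, be the zeros of
$a$. Then the solution of \eqref{alber} exists for all $t\ge0$, and there
are real constants $x_j$ such that
\[
\rho(x,t)=-\sum_{j=1}^N\eta_j^2\sech^2\big(\eta_j(x-2\xi_jt-x_j)\big)
+\frac1{2\pi t}\log\Big|a\Big(\frac x{2t}\Big)\Big|+R(x,t).
\]
As $t\to\infty$, $R=O(t^{-1/2}\log t)$ uniformly for $x\in\R$, and
$R=O(t^{-5/4}\log t)$ uniformly in the region \eqref{away}. In particular,
$\|\rho(t)\|_\infty\to0$ if and only if $N=0$.

{\rm(2) (Landau damping.)} Suppose that $a$ has no zero in
$\overline{\C_-}$. This holds whenever
\[
\|Q_0\|_{L^1(\R^2)}<\frac{2\log2}{c_g}.
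\]
Then the solution is global and, uniformly for $x\in\R$,
\[
\rho(x,t)=\frac1{2\pi t}\log\Big|a\Big(\frac x{2t}\Big)\Big|
+O\Big(\frac{\log t}{t^{5/4}}\Big),\qquad t\to\infty .
\]
Moreover, there is a Hilbert--Schmidt operator $Q_\infty$ such that, with
$\Phi$ given by \eqref{Phi},
\[
\lim_{t\to\infty}\big\|Q(t)-e^{-i\Phi(t)}Q_\infty e^{i\Phi(t)}\big\|_\HS=0 .
\]
\end{theorem}

\begin{remark}
The solitons are density dips for the repulsive gas and intensity peaks for
the focusing equation. The appendix shows that generic data with $N\ge1$
exist for every Penrose-stable $g$. The theorem does not cover the closed,
nowhere dense set of data for which $a$ has a real zero, a multiple zero, or
two zeros with the same real part.
\end{remark}

\appendix
\section{Appendix. Proof of Proposition \ref{generic}}

By \eqref{voltest}, the map $Q_0\mapsto a$ is continuous for the supremum
norm on $\overline{\C_-}$. Openness follows from Rouch\'e's theorem.

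To prove density, take a real function $f\in C_c^\infty(-1,1)$ and $R>1$.
Put
\[
\Pi(x,y)=f(x-R)f(y+R),\qquad Q^\tau=Q_0+\tau\Pi+\bar\tau\Pi^*,\qquad\tau\in\C .
\]
Write $Q_+=(Q_0)_+$, so that $(Q^\tau)_+=Q_++\tau\Pi$. Let $\dot w\in\cW_0$
solve $\cE\dot w'=\Pi W+Q_+\dot w$. The iteration in Proposition \ref{jost}
shows that $\dot w(x,y)=0$ for $x<R-1$. Hence $\Pi\dot w=0$, and
$W+\tau\dot w$ is exactly the operator attached to $Q^\tau$. The
corresponding function is $a+\tau\dot a$, where
\[
\dot a=\sigma[\dot w'],\qquad
\sigma[K](z)=\iint K(x,y)e^{-iz(x-y)}dx\,dy .
\]
Since $\sigma[\cE K]=\varepsilon(z,z)\sigma[K]$, we have
$\varepsilon(z,z)\dot a=\sigma[\Pi W]+\sigma[Q_+\dot w]$.

Let $R\to\infty$, with $z$ in a compact subset of $\overline{\C_-}$. As
$m_W(y,z)\to1$ when $y\to-\infty$,
\[
\sigma[\Pi W]=e^{-2izR}\big(\hat f(z)\hat f(-z)+o(1)\big).
\]
With $\omega(s)=e^{s\im z}$, \eqref{voltest} gives
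$\sup_x|\dot w|_1\lesssim|e^{-2izR}|$. In view of the support of $\dot w$
and the decay of $Q_0$, this implies $\sigma[Q_+\dot w]=o(|e^{-2izR}|)$.
Therefore
\begin{equation}\label{adot}
\dot a(z)=e^{-2izR}\Big(\frac{\hat f(z)\hat f(-z)}{\varepsilon(z,z)}+o(1)\Big),
\qquad R\to\infty .
\end{equation}

Choose a closed half-disc $\mathcal D\subset\overline{\C_-}$ outside which
$|a|\ge\frac12$. Choose $f$ with integral $1$ and with support so small that
$\hat f(\pm z)\ne0$ on $\mathcal D$. Then fix $R$ so large that
$\dot a\ne0$ on $\mathcal D$. For small $\tau$, the zeros of $a+\tau\dot a$
are the solutions in $\mathcal D$ of $-a/\dot a=\tau$. The image of
$\mathcal D\cap\R$ under this smooth map has planar measure zero, and so
does the set of its critical values in $\C_-$. So for almost every small
$\tau$, all zeros are nonreal and simple.

We may thus assume that $a$ has only simple nonreal zeros, and perturb once
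more. The zeros $z_j(\tau)$ are holomorphic near $\tau=0$, with
\[
\frac{dz_j}{d\tau}(0)=-\frac{\dot a(z_j)}{\partial_za(z_j)} .
\]
If $\re z_j=\re z_k$ with $j\neq k$, then $\im z_j\ne\im z_k$. By
\eqref{adot}, the two derivatives have different moduli when $R$ is large.
So $\re(z_j(\tau)-z_k(\tau))$ is a nonconstant harmonic function, and it is
nonzero almost everywhere. Hence $Q^\tau$ is generic for almost every small
$\tau$.

To preserve the condition $\pm(g(D)+Q_0)\ge0$, modify each of the two steps
as follows. After fixing $f$ and $R$, add to $Q_0$ the kernel
$\pm\epsilon\big(f(x-R)f(y-R)+f(x+R)f(y+R)\big)$, and take
$|\tau|<\epsilon$. The total perturbation then has the required sign. For
small $\epsilon>0$, the nonvanishing conditions used above persist by
continuity. This proves the proposition.

Finally, if $z_0\in\C_-$ and $\dot a(z_0)\ne0$, the choice
$\tau=-a(z_0)/\dot a(z_0)$ produces a zero at $z_0$. By Rouch\'e's theorem,
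all generic data close to this $Q^\tau$ have $N\ge1$.

\end{document}
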